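\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,stmaryrd,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}\newcommand{\bE}{\mathbf E}
\newcommand{\bD}{\mathbf D}\newcommand{\bR}{\mathbf R}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
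\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\sK}{\mathscr K}\newcommand{\sP}{\mathscr P}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fh}{\mathfrak h}\newcommand{\fm}{\mathfrak m}
\newcommand{\eff}{\mathrm{eff}}\newcommand{\eps}{\varepsilon}\newcommand{\dd}{\,\mathrm d}
\newcommand{\nn}[1]{\llbracket #1\rrbracket}
\newcommand{\pp}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Driven diffusive systems with general flux]{Invariance principle for driven
diffusive systems with general flux at the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the large-scale fluctuations of the two-dimensional stochastic Burgers
equation with a vector-valued, merely measurable flux, in infinite volume and at fixed
coupling. Under a Gaussian moment condition on the flux, the limit is always a linear
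stochastic heat equation, and the convergence holds in path space. If the second Hermite
coefficient of the flux vanishes, the scaling is diffusive, as predicted by Cannizzaro,
Klose and Moulard. Otherwise it is logarithmically superdiffusive along that coefficient.
The transverse diffusivity then has a finite renormalisation, which also changes the
superdiffusive constant. Earlier limit theorems required a unidirectional flux, for
which this effect is absent. The main new ingredient is a fluctuation-dissipation
relation proved without any sector condition.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Fluctuating hydrodynamics models a conserved density by a stochastic conservation law,
and predicts that the curvature of the flux selects the universality class. In dimension
two, scaling limits confirming this are known when the curvature is non-zero and the flux
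points in one fixed direction \cite{CMT,CKM,Mou}. This article removes both restrictions
for the continuum model of \cite{CKM}, together with every regularity assumption on the
flux.

\subsection{Physical motivation and background}

Van Beijeren, Kutner and Spohn \cite{vBKS} describe a driven diffusive system by
\[
\partial_tu=\tfrac12\Delta u+\nabla\cdot F(u)+\nabla\cdot\xi ,
\]
where $\xi$ is a vector-valued space-time white noise. On $\R^2$, the diffusive rescaling
with time scale $\tau$ multiplies a term of degree $m$ in $F$ by $\tau^{1-m/2}$. The
quadratic term is marginal, and makes the diffusivity along its direction grow like
$(\log t)^{2/3}$. Terms of higher degree are irrelevant in this power counting, but they
still change the diffusivity by a finite amount. If $F$ is unidirectional and has a
quadratic part, the logarithm hides this change. In all other cases it survives in the
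limit, and it has to be extracted from the full nonlinear dynamics at the microscopic scale.

\subsection{The model and main results}

Fix an even, non-negative $\rho\in C_c^\infty(\R^2)$ with $\int\rho=\int\rho^2=1$. For a
Borel function $F=(F_1,F_2)\colon\R\to\R^2$ we study
\begin{equation}\label{e:SBE}
\partial_tu=\tfrac12\Delta u+\rho*\rho*\nabla\cdot F(u)+\rho*\nabla\cdot\xi
\qquad\text{on }\R_+\times\R^2 .
\end{equation}
The model of \cite{CKM} is the case $F_2=0$. We consider stationary solutions
$u_t=\rho*\eta_t$, in which each $\eta_t$ has the law $\PP$ of spatial white noise
(Definition~\ref{d:sol}). They exist for all the fluxes below, and they include the
solution constructed in \cite{CKM}.

Let $\pi_1$ be the standard Gaussian law and $\mathrm{He}_m$ the monic Hermite
polynomials. Write
\[
F=\sum_{m\ge0}\frac{c_m}{m!}\mathrm{He}_m,\qquad
c_m=\int F\,\mathrm{He}_m\dd\pi_1\in\R^2,\qquad
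\tilde F=\sum_{m\ge3}\frac{c_m}{m!}\mathrm{He}_m .
\]
A function has \emph{rank three} if $c_0=c_1=c_2=0$. The constant $c_0$ plays no role.
After a rotation, which also rotates $\rho$, we may assume $c_2=c\,e_1$ with $c\ge0$.

\begin{assumption}\label{a:F}
One of the following holds.
\begin{enumerate}[label=(\Alph*)]
\item $F\in L^{\fp_0}(\pi_1)$, where $\fp_0=5000$.
\item $F\in L^{\fp}(\pi_1)$ for some $\fp>2$, $c>0$, and $F_2$ is affine.
\end{enumerate}
\end{assumption}

Put $\ell=\log\tau$. Let $\Sigma_\tau=\sqrt\tau\,\mathrm{diag}(\ell^{1/3},1)$ if $c>0$
and $\Sigma_\tau=\sqrt\tau\,\mathrm{Id}$ if $c=0$. Define
\[
u^\tau_t(x)=(\det\Sigma_\tau)^{1/2}\,u_{\tau t}(\Sigma_\tau x-\tau t\,c_1),
\]
and define $\eta^\tau$ from $\eta$ in the same way. Each $\eta^\tau_t$ has law $\PP$.

\begin{theorem}\label{t:main}
Let Assumption~\ref{a:F} hold and let $u$ be any stationary solution of \eqref{e:SBE}.
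Let $\mathbb Q\ll\PP$ be a probability measure, and weight the law of the solution by
$\frac{\mathrm d\mathbb Q}{\mathrm d\PP}(\eta^\tau_0)$. As $\tau\to\infty$, $u^\tau$
converges in law in $C(\R_+,\cS'(\R^2))$ to the solution of
\begin{equation}\label{e:SHE}
\partial_tu^\eff=\tfrac12\nabla\cdot D^\eff\nabla u^\eff+\nabla\cdot\sqrt{D^\eff}\,\xi
\end{equation}
with initial law $\mathbb Q$. The matrix $D^\eff$ depends only on $F$ and $\rho$.
\begin{enumerate}[label=(\roman*)]
\item If $c>0$, then
\[
D^\eff=\begin{pmatrix}\Big(\dfrac{3c^2}{8\pi\sqrt\sigma}\Big)^{2/3}&0\\0&\sigma\end{pmatrix},
\qquad 1\le\sigma\le1+C_\rho\|\tilde F_2\|^2_{L^2(\pi_1)} ,
\]
and $\sigma=1$ if and only if $F_2$ is affine.
\item If $c=0$, then
$|e|^2\le e\cdot D^\eff e\le|e|^2+C_\rho\|e\cdot\tilde F\|^2_{L^2(\pi_1)}$ for all
$e\in\R^2$. The first inequality is an equality if and only if $e\cdot F$ is affine.
\end{enumerate}
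\end{theorem}

The constant $\sigma$ in (i) and the matrix in (ii) are given by the Green--Kubo formula
\eqref{e:GK}. The finite-dimensional part of Theorem~\ref{t:main} comes from the next
statement. In it, $P^\eff_t$ is the semigroup of \eqref{e:SHE} and $(\cF^\tau_t)$ is the
filtration of $\eta^\tau$.

\begin{theorem}\label{t:semi}
Under Assumption~\ref{a:F}, for every stationary solution, every $r\in[1,\infty)$ and
every $f\in L^r(\PP)$,
\[
\lim_{\tau\to\infty}\ \sup_{t_0,t\ge0}\
\bE\big|\bE[f(\eta^\tau_{t_0+t})\mid\cF^\tau_{t_0}]-P^\eff_tf(\eta^\tau_{t_0})\big|^r=0 .
\]
\end{theorem}

\subsection{Discussion of the main results}

The theorem of \cite{CKM} assumes that $F_2=0$, that $c>0$, and that $F_1$ is smooth with
$|F_1^{(n)}(y)|\le\exp(\exp(o(n)))e^{\kappa y^2}$ for some $\kappa<1/4$. It gives
convergence of finite-dimensional distributions. Such a flux satisfies (B), so that
setting is contained in ours. Case (A) covers every measurable flux of polynomial or
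exponential growth, with no structural condition. Part (ii) proves, under (A), the
diffusive behaviour predicted in a footnote of \cite[Sec.~1.3]{CKM}.

Three examples show what is new. The flux $(|u|,0)$ is superdiffusive with
$c=\sqrt{2/\pi}$. The fluxes $(u^3,0)$ and $(\operatorname{sign}u,0)$ are diffusive, with
$D^\eff_{11}>1$. For $(u^2,u^3)$ we have $\sigma>1$, so the cubic term changes
\emph{both} entries of $D^\eff$. Thus the limit is in general not determined by $c_2$.

\begin{remark}
For $F=(\lambda u^2,0)$ we have $c=2\lambda$, and (i) gives
$D^\eff_{11}=(3/2\pi)^{2/3}\lambda^{4/3}$. This is the constant of \cite{CMT}. The
expression displayed in \cite[Sec.~1.2]{CKM} is twice as large, apparently because of a
slip in normalisation.
\end{remark}

One would like the theorem for every $F\in L^\fp(\pi_1)$ with $\fp>2$. We prove this only
in case (B). When $c=0$ or $F_2$ is not affine we need the larger exponent $\fp_0$, which
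we have not optimised, and the remaining range is open. We do not claim that solutions are
unique for rough $F$; the theorems hold for all of them.

\subsection{Comparison to the literature}

\begin{itemize}[leftmargin=*]
\item \emph{The critical dimension.} The $(\log t)^{2/3}$ law for the asymmetric exclusion
process, up to subleading factors, is due to Yau \cite{Yau}. The scaling limit for
quadratic $F$ was obtained in \cite{CMT} and extended in \cite{CKM}, in the spirit of the
one-dimensional results \cite{HQ,GP}. Moulard \cite{Mou} proved an invariance principle for
the exclusion process, including tightness on superdiffusive scales. He assumes uniaxial
asymmetry, and without it indicates only tightness and the order of the diffusivity. The
Ansatz of Section~\ref{s:ansatz} and its flow equation come from \cite{CMT}, and the idea
of truncating it comes from \cite{CKM}. Our version has widely separated scales, which
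allows a short self-contained proof.

\item \emph{Fluctuation-dissipation relations.} In $d\ge3$, such a relation was proved for
the exclusion process by Landim and Yau \cite{LY} and led to Gaussian fluctuations
\cite{CLO}; see \cite{CGT} for the quadratic Burgers equation. These proofs rest on a
graded sector condition \cite{KLO}. It is not available here, because the generator can
change the degree by any amount and its quadratic part is infrared divergent. We borrow
instead from homogenisation: stream matrices and truncation for divergence-free drifts
\cite{Oel}, coarse-grained bounds on the coefficients \cite{ABK}, and localisation by
conditional expectations \cite{GGM}. We also use an Ornstein--Uhlenbeck commutator
estimate of the kind introduced in \cite{AF}.
\end{itemize}

\subsection*{Organisation of the article}
Section~\ref{s:prelim} fixes notation. Section~\ref{s:micro} treats solutions and the
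generator. Section~\ref{s:proof} proves the main results, starting with an outline.
Appendix~\ref{s:app} solves an auxiliary local problem.

\section{Preliminaries}\label{s:prelim}

\subsection{Notations and Wiener space analysis}

Implicit constants may depend on $\rho$, $F$ and Lebesgue exponents, but not on $\tau$ or
on the degree unless indicated. The exponents $\fp,\fq>2$ always satisfy
$1/\fp+1/\fq=1/2$. We set $\theta(p)=\int\rho(x)e^{-\iota p\cdot x}\dd x$.

We identify $\psi\in L^2(\PP)$ with the Fourier transforms $\psi_n(p_1,\dots,p_n)$ of its
symmetric Wiener kernels, normalised so that $\|\psi\|^2=\sum_n\int|\psi_n|^2$. We call
the $p_k$ momenta, and the largest $n$ with $\psi_n\ne0$ the degree. We use the multipliers
\[
\cN=n,\quad \cQ_{ij}=\sum_k(e_i\cdot p_k)(e_j\cdot p_k),\quad \cQ_j=\cQ_{jj},\quad
\cQ=\cQ_1+\cQ_2,\quad \cM=\tau^{-1}+\cQ ,
\]
and the norms $\|\psi\|_{\pm1}=\|\cM^{\pm1/2}\psi\|$. Let $\cD_x$ be the Malliavin
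derivative and $b_x=(\rho*\cD)_x$. Then $u_x:=(\rho*\eta)(x)=b_x+b_x^*$ and
$\E\int|\nabla\cD_x\psi|^2\dd x=\|\cQ^{1/2}\psi\|^2$.

We recall hypercontractivity \cite{Jan} and the Gaussian Poincar\'e inequality \cite{Pis}:
\[
\|\psi\|_{L^\fq}\le\|(\fq-1)^{\cN/2}\psi\|,\qquad
\|\psi-\E\psi\|_{L^r}\lesssim_r\big\|\,\|\cD\psi\|_{L^2(\R^2)}\big\|_{L^r}
\quad(1\le r<\infty).
\]
For an operator $0\le C\le1$ on $L^2(\R^2)$, let $\Gamma(C)\psi(\eta)$ be the average of
$\psi(C\eta+\sqrt{1-C^2}\,\eta')$ over an independent copy $\eta'$. The operator
$\Gamma(C)$ is self-adjoint and non-negative, and it contracts every $L^r(\PP)$. Moreover
$\cD\Gamma(C)=C\Gamma(C)\cD$, with $C$ acting on $x$. The conditional expectation
$\Pi_\delta=\Gamma(\mathbf 1_{|p|>\delta})$ is the multiplier $\mathbf 1_{\fm>\delta}$,
where $\fm=\min_k|p_k|$. We write $U_z$, $z\in[0,1]$, for the operator
$\mathrm{He}_m\mapsto z^m\mathrm{He}_m$ on functions of one variable.

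\subsection{Translation averages}

Let $\sP$ be the set of finite sums of Wiener integrals of order at least two with
$C_c^\infty$ kernels. Write $g_x$ for the translate of $g$ by $x$, and set
\[
\pp{g,h}=\int\mathrm{Cov}(g,h_x)\dd x
=(2\pi)^2\sum_{n\ge2}\int_{p_1+\dots+p_n=0}\overline{g_n}\,h_n .
\]
The completion $\sK$ of $\sP$ consists of symmetric $L^2$ functions on these hyperplanes.
Its norm is $\nn\cdot$, and $\nn g_{\pm1}=\nn{\cQ^{\pm1/2}g}$. A square-integrable function
of $\eta$ in a bounded region defines an element of $\sK$ once its chaoses $0$ and $1$ are
discarded. An element of $\sK$ is \emph{regular} if it has finite degree and
$\nn{(1+\cQ)^{1/2}g}<\infty$. It can then be approximated in this norm by elements of
$\sP$ of no larger degree.

The field $\bD_xg=\int\cD_xg_y\dd y$ is stationary. It satisfies
$\E|\bD_0g|^2=\nn{\cN^{1/2}g}^2$ and $\E|\nabla\bD_0g|^2=\nn g_1^2$, so it is defined for
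regular $g$. Summing over translations turns an identity involving
$\langle\cdot,\cdot\rangle$, $\cD$ and $\E\int\!\dd x$ into the same identity with
$\pp{\cdot,\cdot}$, $\bD$ and $\E$ at $x=0$. We treat the two settings together. For a
random field $\beta$, the norm $|\beta|_\fq$ is $(\int\|\beta_x\|^2_{L^\fq}\dd x)^{1/2}$ in
the first setting and $\|\beta_0\|_{L^\fq}$ in the second. We also put
\[
[\beta]_\fq=|\nabla\rho*\beta|_\fq+|\Delta\rho*\beta|_\fq,\qquad\text{so that}\qquad
[\beta]_2\lesssim|\nabla\beta|_2 .
\]

\section{Analysis of the microscopic equation}\label{s:micro}

\subsection{Stationary solutions}

The following notion is modelled on \cite{GJ}.

\begin{definition}\label{d:sol}
A stationary solution of \eqref{e:SBE} is a process $u_t=\rho*\eta_t$, with
$\eta\in C(\R_+,\cS')$, such that:
\begin{enumerate}[label=(\roman*)]
\item each $\eta_t$ has law $\PP$;
\item for each $\varphi\in\cS$, the process
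$\eta_t(\varphi)-\eta_0(\varphi)-\int_0^t\big(\tfrac12\eta_{t'}(\Delta\varphi)
-\int F(u_{t'})\cdot\nabla\rho*\varphi\big)\dd t'$
is a continuous martingale with bracket $t\|\nabla\varphi\|_{L^2}^2$;
\item for each $T$, the process $(\eta_{T-t})_{t\le T}$ satisfies (ii) with $-F$ in place
of $F$.
\end{enumerate}
\end{definition}

The solution of \cite[Sec.~3.1]{CKM} has these properties for the test functions
$\rho*\varphi$, $\varphi\in C_c^\infty$. Such functions are dense in $H^2(\R^2)$ because
$\theta\ne0$ almost everywhere. Each term in (ii) is continuous from $H^2$ to $L^2$, so
that solution is a stationary solution in our sense.

\begin{proposition}
A stationary solution exists for every $F\in L^2(\pi_1)$.
\end{proposition}

\begin{proof}
Suppose first that $F\in C_b^\infty$. Project the equation for $\eta$ onto the modes
$|p|\le n$ of the torus of side $n$. The nonlinear drift is orthogonal to $\eta$, since
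$\int\nabla u\cdot F(u)=0$. Its divergence vanishes by the symmetry $p\mapsto-p$. Hence
the projected white noise is invariant, and time reversal changes $F$ to $-F$. The drift
and the bracket of $\eta_t(\varphi)$ are bounded in $L^2$ uniformly in $n$. The processes
are therefore tight by Mitoma's criterion \cite{Mit}, which reduces tightness in
$C(\R_+,\cS')$ to that of each $\eta(\varphi)$. Any limit satisfies (i)--(iii).

In general, take $F^n\in C_b^\infty$ converging to $F$ in $L^2(\pi_1)$. The corresponding
solutions are tight for the same reason. For any process satisfying (i), replacing $F$ by
$F^k$ changes the drift by $O_\varphi(\|F-F^k\|_{L^2})$ in $L^2$. So we may fix $k$, pass
to the limit in $n$, and then let $k\to\infty$.
\end{proof}

From now on $\eta_t$ is viewed in the moving frame, that is, replaced by
$\eta_t(\cdot-c_1t)$.

\subsection{The generator}

Set $\cA[F]\psi=-\int F(u_x)\cdot\nabla b_x\psi\dd x$. For polynomial $F$, normal ordering
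gives
\begin{equation}\label{e:normal}
\cA[F]=-\sum_{m,n\ge1}\frac1{m!\,n!}\int(b_x^*)^n\,c_{m+n-1}\cdot\nabla(b_x^m)\dd x ,
\end{equation}
because the terms with $n=0$ are total derivatives. This operator is skew-symmetric. By
It\^o's formula, the generator on cylindrical polynomials is
\[
\cL=-\tfrac12\cQ+\cA_0+\cA_++\cA_-+\cA[\tilde F].
\]
Here $\cA_0$ is the multiplier $\sum_k\iota\,c_1\cdot p_k(1-\theta(p_k)^2)$, so that
$|\cA_0|\lesssim\sum_k|p_k|^2\min(1,|p_k|)$. Also $\cA_-=-\cA_+^*$, and $\cA_+$ is the
operator
\begin{equation}\label{e:vertex}
(\cV\psi)_{n+1}=\frac1{\sqrt{n+1}}\sum_{k<l}v(p_k,p_l;\bar p)\,\psi_n(p_k+p_l,\bar p)
\end{equation}
with $v(q,q')=-\frac{\iota c}{2\pi}\,e_1\cdot(q+q')\,\theta(q)\theta(q')\theta(q+q')$.
The symbol $\bar p$ stands for the remaining momenta. In $\sK$ the total momentum is zero,
so there $\cL=-\frac12\cQ+\cA[F]$.

In the next lemma $v$ is any amplitude symmetric in $q,q'$ and in $\bar p$. The integrands
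are evaluated at $q,q'=p_k/2\pm r$ and $\bar p=(p_l)_{l\ne k}$.

\begin{lemma}\label{l:vertex}
Let $\omega(q,q';\bar p)>0$. Suppose that the sum of $\omega$ over the pairs $k<l$ with
$v\ne0$ is at most a multiplier $\cW$. Then
\[
\cV^*\cW^{-1}\cV\le\frac12\sum_k\int\frac{|v|^2}{\omega}\dd r .
\]
If at each point at most one pair has $v\neq0$, then
$\cV^*\cW\cV=\frac12\sum_k\int\cW|v|^2\dd r$ for every multiplier $\cW$. Both statements
also hold in $\sK$.
\end{lemma}

\begin{proof}
Apply Cauchy--Schwarz with weights $\omega$ to the sum in \eqref{e:vertex}. By symmetry
the $\binom{n+1}2$ resulting integrals are equal. In the second case there are no cross
terms.
\end{proof}

Taking $\omega=1$, $\omega=|q|^2+|q'|^2$ and $\omega=\cM$ gives, on the $n$-th chaos,
\begin{equation}\label{e:crude}
\cA_+^*\cA_+\lesssim n^2\cQ,\qquad
\cA_+^*\cQ^{-1}\cA_+\lesssim n\sum_k|p_k|^2\log(2+|p_k|^{-1}),\qquad
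\cA_+^*\cM^{-1}\cA_+\lesssim n^2\ell\,\cQ .
\end{equation}

We next write $\cA[F]$ as an antisymmetric form in two ways. Let $k_t=e^{t\Delta/2}\rho$
and $z_t=\|k_t\|_{L^2}$. Then $z_t\asymp(1+t)^{-1/2}$ and $1-z_t\asymp\min(t,1)$. Define
\[
G[F]=\int_0^1z\,U_zF'\dd z,\qquad G_t(x)=(U_{z_t}F')\big(k_t*\eta(x)/z_t\big),
\]
and define $G_t'$ like $G_t$, with $F''$ in place of $F'$. Thus
$\cD_yG_t(x)=G'_t(x)k_t(x-y)$. These objects make sense for measurable $F$, since Gaussian
integration by parts in Mehler's formula gives
\begin{equation}\label{e:mehler}
\|U_zF^{(j)}\|_{L^r}\lesssim(1-z)^{-j/2}\|F\|_{L^r},\qquad j=1,2,\quad 2\le r\le\infty .
\end{equation}
If $F$ has rank three, hypercontractivity gives
$\|U_zF'\|_{L^\fp}\lesssim z^2\|F\|_{L^2}$ for small $z$. Therefore
\begin{equation}\label{e:Gt}
\|G_t\|_{L^\fp}\lesssim\varpi_t\|F\|_{L^\fp},\qquad
\|G'_t\|_{L^\fp}\lesssim(1+t^{-1})\|F\|_{L^\fp},\qquad \varpi_t:=(t+t^2)^{-1/2}.
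\end{equation}

\begin{lemma}\label{l:forms}
Let $F\in L^\fp(\pi_1)$ and let $\phi,\psi$ be polynomials with Schwartz kernels. Then
\begin{equation}\label{e:local}
\langle\phi,\cA[F]\psi\rangle
=\E\int G[F](u_x)\cdot(\nabla b_x\phi\;b_x\psi-b_x\phi\;\nabla b_x\psi)\dd x .
\end{equation}
If $F$ has rank three, then also $\langle\phi,\cA[F]\psi\rangle=\fh(\cD\phi,\cD\psi)$,
where, with $\alpha_t=k_t*\alpha$ and $\beta_t=k_t*\beta$,
\[
\fh(\alpha,\beta)=\frac12\int_0^\infty\E\int
G_t\cdot(\Delta\alpha_t\,\nabla\beta_t-\nabla\alpha_t\,\Delta\beta_t)\dd x\dd t .
\]
Moreover $|\fh(\alpha,\beta)|\lesssim\|F\|_{L^\fp}\,|\nabla\alpha|_2\,[\beta]_\fq$.
\end{lemma}

\begin{proof}
Each of the two terms of $\fh$ at time $t$ has the form $\E\int G_tXY$. Here $X$ is a
derivative of $\alpha_t$, $Y$ is a derivative of $\beta_t$, and
\begin{equation}\label{e:XY}
|X|_2\,|Y|_r\lesssim(1+t)^{-1/2}\,|\nabla\alpha|_2\,[\beta]_r\qquad(r=2,\fq).
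\end{equation}
The bound on $\fh$ follows from H\"older's inequality and \eqref{e:Gt}.

Both identities are continuous in $F\in L^\fp$, so we may take $F$ polynomial. We have
$G[F]=\sum_j\frac{c_{j+1}}{(j+2)\,j!}\mathrm{He}_j$. Normal ordering the right-hand side of
\eqref{e:local} and integrating by parts in $x$ gives \eqref{e:normal}.

For the second identity, let $\cA_t$ be \eqref{e:normal} with $b$ replaced by $k_t*\cD$.
Then $\langle\phi,\cA_t\psi\rangle\to0$ as $t\to\infty$. Differentiate in $t$ using
$\partial_tk_t=\frac12\Delta k_t$, after moving $\nabla$ onto the creation operators in the
term where $\partial_t$ hits an annihilation operator. Since
$G_t=\sum_j\frac{c_{j+1}}{j!}{:}(k_t*\eta)^j{:}$, we find that
$-\partial_t\langle\phi,\cA_t\psi\rangle$ is the integrand of $\fh(\cD\phi,\cD\psi)$.
\end{proof}

By hypercontractivity, for $F$ of rank three,
\begin{equation}\label{e:hyper}
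\|\cA[F]\psi\|_{-1}\lesssim\|F\|_{L^\fp}\|(\fq-1)^{\cN/2}\psi\|_1,
\qquad
\nn{\cA[F]\psi}_{-1}\lesssim\|F\|_{L^\fp}\nn{(\fq-1)^{\cN/2}\psi}_1 .
\end{equation}
Together with \eqref{e:crude} and duality, this shows that for $\psi$ of degree at most $n$
\begin{equation}\label{e:cont}
\|\cL\psi\|_{-1}\lesssim_n\sqrt\ell\,\|\psi\|_1,\qquad
\nn{\cL\psi}_{-1}\lesssim_n\nn{(1+\cQ)^{1/2}\psi}.
\end{equation}
The same bounds hold for $\cL^*$. We use them to extend $\cL$ by continuity.

The first part of the next lemma is the It\^o trick of \cite{GJ}.

\begin{lemma}\label{l:ito}
For $t_0\ge0$ and $T\lesssim\tau$,
\begin{equation}\label{e:ito}
\Big\|\sup_{t\le T}\Big|\int_{t_0}^{t_0+t}h(\eta_{t'})\dd t'\Big|\,\Big\|_{L^2}
\lesssim\sqrt T\,\|h\|_{-1}.
\end{equation}
This defines the integral whenever $\|h\|_{-1}<\infty$. For $h$ of finite degree the bound
holds in $L^4$, with a constant depending on the degree. If $\psi$ has finite degree and
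$\|\psi\|_1<\infty$, then for each $t$, almost surely,
\begin{equation}\label{e:dynkin}
\psi(\eta_t)-\psi(\eta_0)=\int_0^t\cL\psi(\eta_{t'})\dd t'+M^\psi_t ,
\end{equation}
where $M^\psi$ is a continuous martingale with bracket
$\int_0^t\|\nabla\cD\psi(\eta_{t'})\|^2_{L^2(\R^2)}\dd t'$.
\end{lemma}

\begin{proof}
For a cylindrical polynomial $\phi$, \eqref{e:dynkin} is It\^o's formula, and
$\cL\phi\in L^2$ because $\fp>2$. Adding the formula for the reversed process expresses
$\int\cQ\phi$ through a forward and a backward martingale, each with expected bracket
$T\|\cQ^{1/2}\phi\|^2$. For $h=\cM\phi$, the remaining term $\tau^{-1}\int\phi$ has norm at
most $T\tau^{-1/2}\|h\|_{-1}$. This gives \eqref{e:ito} on a dense set. The $L^4$ bound
follows from the Burkholder--Davis--Gundy inequality and hypercontractivity. Finally,
\eqref{e:dynkin} extends by density, using \eqref{e:cont} and \eqref{e:ito}.
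\end{proof}

\section{Proof of the main results}\label{s:proof}

\subsection{Main ideas and roadmap}

Given a macroscopic observable, we look for a nearby $\psi$ such that $\cL\psi$ is close in
$\|\cdot\|_{-1}$ to the effective generator applied to that observable. The function $\psi$
has two layers. The first is an Ansatz $s$ which involves only small momenta and produces
the logarithm (Section~\ref{s:ansatz}). The second attaches to $\nabla\cD s$ a local
function $g$, chosen so that $-\cL g$ approximates the components of the current that have
no quadratic part. Section~\ref{s:nonq} shows that the two layers decouple.

The main difficulty is to find $g$ (Section~\ref{s:FD}). We add a mass $\lambda(1+\cN)$ to
the corrector equation and solve it with bounds polynomial in $1/\lambda$. To remove the
mass, we cut off the \emph{smallest} momentum, averaging the cut-off over $J\asymp\log(1/\lambda)$
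scales. The commutator with the generator gains a factor $J^{-1}$, whereas the infrared
divergence of the quadratic term costs only $J^{1/2}$.

\subsection{Estimates for the non-quadratic part of the generator}\label{s:nonq}

We first show that small frequencies see only the mean square of the coefficient $G_t$.

\begin{lemma}\label{l:avg}
Let $F$ have rank three, with $\|F\|_{L^\fp}\le1$, and let $\delta\le1$.
\begin{enumerate}[label=(\alph*)]
\item If $\alpha$ or $\beta$ has frequencies in $x$ bounded by $\delta$, then
$|\fh(\alpha,\beta)|\lesssim|\nabla\alpha|_2\,([\beta]_2+\delta^a[\beta]_\fq)$.
Here $a=a(\fp)>0$, and $a=1/4$ if $\fp\ge4$.
\item $|\fh(\alpha,\Pi_\delta\beta)-\fh(\Pi_\delta\alpha,\beta)|
\lesssim\delta^{1/4}\,|\nabla\alpha|_2\,[\beta]_\fq$, where $\Pi_\delta$ acts at fixed $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use \eqref{e:XY} and the fact that
$\int_0^\infty\varpi_t(1+t)^{-1/2}(t+t^{-1})^{1/4}\dd t<\infty$.

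(a) Let $K=\delta^2K_1(\delta\,\cdot)$, with $K_1$ an even Schwartz function, be a kernel
that reproduces frequencies at most $\delta$. If $K*X=X$, then
\[
\Big|\E\int G_tXY\Big|=\Big|\E\int X\;K*(G_tY)\Big|
\le\E\int|X|\,(|K|*|G_t|^2)^{1/2}(|K|*|Y|^2)^{1/2}.
\]
The same holds with $X$ and $Y$ exchanged if $K*Y=Y$. Put $Z=|K|*(|G_t|^2-\E|G_t|^2)$, so
that $(|K|*|G_t|^2)^{1/2}\lesssim\varpi_t+|Z|^{1/2}$. By H\"older's and Minkowski's
inequalities, the last display is at most a constant times
$\varpi_t|X|_2|Y|_2+\|Z(0)\|_{L^{\fp/2}}^{1/2}|X|_2|Y|_\fq$.

We have $\cD Z(0)=2k_t*(|K|\,G_t\cdot G'_t)$. Let $r=\min(2,\fp/2)$. The Poincar\'e, Young
and Minkowski inequalities give
\[
\|Z(0)\|_{L^{\fp/2}}\lesssim\|K\|_{L^r}\|G_t\|_{L^\fp}\|G_t'\|_{L^\fp}
\lesssim\varpi_t^2\,\delta^{2-2/r}(t+t^{-1}).
\]
Trivially also $\|Z(0)\|_{L^{\fp/2}}\lesssim\varpi_t^2$. Take the geometric mean of the two
bounds and integrate in $t$. This gives (a) with $a=(1-1/r)/2$.

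(b) Since $\Pi_\delta$ is a conditional expectation,
\[
\E[G_t(X\,\Pi_\delta Y-Y\,\Pi_\delta X)]
=\E[(G_t-\Pi_\delta G_t)(X\,\Pi_\delta Y-Y\,\Pi_\delta X)].
\]
The part of $k_t$ with frequencies at most $\delta$ has $L^2$ norm $O(\delta)$. The
Poincar\'e inequality in these modes gives
$\|G_t-\Pi_\delta G_t\|_{L^\fp}\lesssim\varpi_t\min(1,\delta(t+t^{-1}))$. We conclude by
H\"older's inequality.
\end{proof}

For the rest of the paper, set
\[
W=(\log\ell)^3,\qquad\Lambda=e^W,\qquad N=\lceil(\log\ell)^2\rceil,\qquad
\delta_\tau=2\Lambda^{-1/2}.
\]
Then $C^N\ell^C\delta_\tau^a\to0$ for all $C,a>0$. Call $s=s^\tau$ \emph{slow} if its
degree is at most $2N$ and all its momenta are at most $\delta_\tau$. For such $s$, the
symbol $\simeq$ means equality up to a term whose $\|\cdot\|_{-1}$ norm is $o(1)\|s\|_1$.
Let $g_x^\dagger$ denote Wick multiplication by $g_x$, and define
\[
\cT^j_gs=\int g_x^\dagger\,\partial_j\cD_xs\dd x .
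\]

\begin{lemma}\label{l:two}
Fix $g\in\sP$ and a polynomial flux $P$ with generator $\cL_P$. Let $s$ be slow.
\begin{enumerate}[label=(\alph*)]
\item $\|\kappa_1^\cN(1+\cQ)^{1/2}\cT^j_gs\|\lesssim_g\|\kappa_2^\cN s\|_1$ for fixed
$1\le\kappa_1<\kappa_2$.
\item If $\nn g_{-1}<\infty$, then
$\|\cT^j_gs\|_{-1}\le\nn g_{-1}\|\cQ_j^{1/2}s\|+o(1)\|s\|_1$.
\item $\cA[\tilde P]s\simeq-\sum_j\cT^j_{\tilde P_j(u_0)}s$.
\item $\cL_P\cT^j_gs\simeq\cT^j_{\cL_Pg}s+\sum_i\pp{P_i(u_0),g}\,\cQ_{ij}s$, where the
first chaos is discarded from $\cL_Pg$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\delta=\delta_\tau$ and $h_x=\partial_j\cD_xs$, so that
$\int\|h_x\|^2\dd x=\|\cQ_j^{1/2}s\|^2$. Suppose $g$ has order $n$. The kernel of
$\int g^\dagger_xh_x\dd x$ is the symmetrisation of
$g_n(q)\hat h(q_1+\dots+q_n;\bar p)$, up to a factor polynomial in the degree. This gives
(a). It also gives, for any family $(h_x)$ of degree $O(N)$,
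\begin{equation}\label{e:CS1}
\Big\|\int g_x^\dagger h_x\dd x\Big\|_{-1}^2\lesssim N^C
\sup_k\int_{\sum q_l=k}\frac{|g_n(q)|^2}{\tau^{-1}+|q|^2}\;\int\|h_x\|^2\dd x .
\end{equation}
Similarly, let $\cV$ replace $m$ momenta $p$ by $n$ momenta $q$ of the same sum, with
amplitude $V(q;p)$. Cauchy--Schwarz in $p$ gives
\begin{equation}\label{e:CS2}
\|\cV s\|_{-1}^2\lesssim N^C\|s\|_1^2\;\sup_k\int_{\sum p_l=k,\;|p_l|\le\delta}\;
\int_{\sum q_l=k}\frac{|V(q;p)|^2}{|p|^2(\tau^{-1}+|q|^2)} .
\end{equation}
For $n\ge2$ and a rapidly decreasing numerator, the integrals over $q$ are $O(\ell)$.

(b) The hypothesis forces $g_2(0,0)=0$, so $|g_2(q)|\lesssim|q|$. By dominated convergence,
\[
I(k)=(2\pi)^2\sum_n\int_{\sum q_l=k}|g_n(q)|^2|q|^{-2}
\]
tends to $\nn g_{-1}^2$ as $k\to0$. The region $\min_l|q_l|\le\delta$ contributes
$O(\delta)$ to $I(k)$, uniformly in $k$. By \eqref{e:CS1} the corresponding part of $g$ is
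negligible. The remaining part $g'$ has all momenta above $\delta$, so it is independent of
$h$. By Plancherel's identity in $x$, its contribution has squared norm at most
\[
\Big\|\int(\cQ^{-1/2}g')_x\,h_x\dd x\Big\|^2\le\sup_{|k|\le\delta}I(k)\int\|h_x\|^2\dd x .
\]

(c) In \eqref{e:normal}, the terms with $m=1$ give the right-hand side with $b$ in place of
$\cD$. As $\theta(p)=1+O(\delta^2)$ for $|p|\le\delta$, the difference is negligible by
\eqref{e:CS1}. The terms with $m\ge2$ have $m+n\ge4$ and
$|V|\lesssim|k|\prod_l|\theta(q_l)|$. If $n\ge2$, use $|k|\lesssim|p|$; the supremum in
\eqref{e:CS2} is $O(\delta^2\ell)$. If $n=1$, then $k=q$ and $m\ge3$. The supremum is then
at most a constant times $\sup_k\int|p|^{-2}=O(\delta^2)$.

(d) Move the annihilation operators of $\cL_P$ through $g_x^\dagger$. The terms in which
all of them are contracted with $g$ give $\int(\cL_Pg)^\dagger_xh_x\dd x$, with the first
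chaos included. The terms in which none is contracted give
$\int g_x^\dagger\cL_Ph_x\dd x$. Every amplitude in $\cL_P$ contains a factor of incoming
momentum, so $\|\cL_Ph_x\|\lesssim N^C\delta\|h_x\|$. These terms are negligible by
\eqref{e:CS1}.

Each partial contraction is an operator as in \eqref{e:CS2} with $m\ge2$. Its amplitude
satisfies $|V|\le|p_1|\nu(q)$ with $\nu$ rapidly decreasing, the factor $|p_1|$ coming from
$\partial_j$. If $n=1$, the only created momentum comes from \eqref{e:normal}, whose
amplitude is proportional to the sum of the momenta it creates. So in that case
$\nu(q)\lesssim|q|$. In all cases the supremum in \eqref{e:CS2} is $O(\delta^2\ell)$.

It remains to treat the first chaos of $\cL_Pg$. Since $g$ is orthogonal to the first chaos,
\[
\langle\eta(\varphi),\cL_Pg\rangle=\langle\cL_P^*\eta(\varphi),g\rangle
=\int\nabla\rho*\varphi(x)\cdot\mathrm{Cov}(P(u_x),g)\dd x .
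\]
Its contribution is therefore the multiplier
$\sum_i\pp{P_i(u_0),g}\cQ_{ij}+O(\sum_k|p_k|^3)$, and the last term is negligible.
\end{proof}

\subsection{The fluctuation-dissipation relation}\label{s:FD}

Throughout this subsection (A) holds. Let $h\in L^{\fp_0}(\pi_1)$ be a scalar function of
rank three, with Hermite coefficients $h_m$, and put $w=h(u_0)$. The function $\rho*k_t$
has mass one and lies between $0$ and $\min(1,C/t)$. Hence
\begin{equation}\label{e:w}
\nn w_{-1}^2=\frac12\sum_{m\ge3}\frac{h_m^2}{m!}\int_0^\infty\!\!\int(\rho*k_t)^m\dd x\dd t
\lesssim\|h\|_{L^2}^2 .
\end{equation}

\begin{theorem}\label{t:FD}
We have $\inf_{g\in\sP}\nn{w+\cL g}_{-1}=0$.
\end{theorem}

The proof starts from the following lemma, which is proved in Appendix~\ref{s:app}.

\begin{lemma}\label{l:massive}
For every small $\lambda>0$ there is $g\in\sP$, depending only on $\eta$ in a ball of
radius $2\lambda^{-3}$, such that
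$\big\|\,\|\cD g\|_{L^2(\R^2)}\big\|_{L^4}\lesssim\lambda^{-22}$ and, for all regular $\phi$,
\begin{equation}\label{e:massive}
|\pp{\phi,(\lambda+\lambda\cN-\cL)g-w}|\le\lambda\,\nn{(\cN+\cQ)^{1/2}\phi}.
\end{equation}
\end{lemma}

Let $J=\frac18\log(1/\lambda)$, and let $\mu$ be the probability measure
$\mathrm d\delta/(J\delta)$ on $[\lambda^{1/4},\lambda^{1/8}]$. Define
$\chi=\int\Pi_\delta\,\mu(\mathrm d\delta)$. This is a non-decreasing function $\chi(\fm)$
of the smallest momentum, and it is $J^{-1}$-Lipschitz in $\log\fm$. We will use the
inequality
\begin{equation}\label{e:log}
x^2\log^j(y/x)\lesssim y^2\qquad(0<x\le y,\ j=2,3).
\end{equation}

\begin{lemma}\label{l:comm}
Uniformly in the degree, $\nn{[\cA_\pm,\chi]\phi}_{-1}\lesssim J^{-1/2}\nn\phi_1$.
\end{lemma}

\begin{proof}
The two commutators are adjoint to each other, so we treat $\cA_+$ on the $n$-th chaos,
$n\ge2$. The commutator has the form \eqref{e:vertex}, with amplitude
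$v\,(\chi(\fm_{\rm in})-\chi(\fm_{\rm out}))$. Here $p=q+q'$, $\fm'=\min_l|\bar p_l|$,
$\fm_{\rm in}=\min(|p|,\fm')$ and $\fm_{\rm out}=\min(|q|,|q'|,\fm')$. We split the
amplitude into two parts and apply Lemma~\ref{l:vertex} to each.

Suppose $\fm_{\rm out}<\fm_{\rm in}$. Then the pair $q,q'$ contains the smallest outgoing
momentum, which is almost everywhere unique. So for $\omega=\max(|q|,|q'|)^2$ we may take
$\cW=\cQ$. As $|v|^2/\omega\lesssim1$, the bound of Lemma~\ref{l:vertex} is at most a
constant times
\[
nJ^{-2}\int_{|q|<\fm_{\rm in}}\log^2(\fm_{\rm in}/|q|)\dd q
\lesssim J^{-2}n\,\fm_{\rm in}^2\le J^{-2}\cQ .
\]

Suppose $\fm_{\rm out}>\fm_{\rm in}$. Then $p$ is the smallest incoming momentum, so only
one $k$ contributes. The difference of the cut-offs is at most $J^{-1}\log(\fm'/|p|)$, and
it vanishes unless $\fm'\ge\lambda^{1/4}$. In that case
$\log(2+1/|p|)\lesssim J+\log(\fm'/|p|)$. Take $\omega=|q|^2+|q'|^2$ and $\cW=n\cQ$. By
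\eqref{e:log}, the commutator is bounded by a constant times
\[
nJ^{-2}|p|^2\log^2(\fm'/|p|)\,\log(2+1/|p|)\lesssim J^{-1}n\,\fm'^2\lesssim J^{-1}\cQ .
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:FD}]
Let $g$ be as in Lemma~\ref{l:massive}. Taking $\phi=g$ in \eqref{e:massive} and using
\eqref{e:w} gives
\begin{equation}\label{e:energy}
\nn g_1^2+\lambda\nn{\cN^{1/2}g}^2\lesssim1 .
\end{equation}
The element $\chi g$ is regular. By \eqref{e:cont} and density, it suffices to show that
$\nn{w+\cL\chi g}_{-1}\to0$ as $\lambda\to0$. Write
\[
w+\cL\chi g=(1-\chi)w+\chi(w+\cL g)+[\cA_++\cA_-,\chi]g+[\cA[\tilde F],\chi]g ,
\]
and test against a regular $\phi$ with $\nn\phi_1\le1$.

The first term tends to zero by \eqref{e:w} and dominated convergence. On the range of
$\chi$ we have $\cN\le\lambda^{-1/2}\cQ$. By \eqref{e:massive} and \eqref{e:energy}, the
second term is therefore $O(\lambda\cdot\lambda^{-1/4}\cdot\lambda^{-1/2})$. The third is
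$O(J^{-1/2})$ by Lemma~\ref{l:comm}.

For the last term, write $\bD\chi\phi=\chi\bD\phi-\bR\phi$, where
\[
\bR\phi=\int\Pi_\delta\,\mathbf 1_{|\nabla|\le\delta}\,\bD\phi\;\mu(\mathrm d\delta).
\]
The field $\bR\phi$ has frequencies in $x$ at most $\lambda^{1/8}$. Let $p$ be the momentum
dual to $x$ and $\fm'$ the smallest of the others. Then $\bR\phi$ is obtained from
$\bD\phi$ by multiplying by $\mu([|p|,\fm'))$. This factor vanishes unless $p$ is the
smallest momentum, and it is then at most $J^{-1}\log(\fm'/|p|)$. By \eqref{e:log},
\begin{equation}\label{e:R}
|\nabla\bR\phi|_2\lesssim J^{-1}\nn\phi_1 .
\end{equation}

We need $L^\fq$ bounds on $\bD g$ and $\bR g$. Only translates by $O(\lambda^{-3})$
contribute to $\rho*\bD g$ at a given point, so
$[\bD g]_4\lesssim\lambda^{-6-22}$. The fields $X=\nabla\rho*\bD g$ and
$X=\Delta\rho*\bD g$ are centred, with range of dependence $O(\lambda^{-3})$. Split the
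plane into squares of that size and apply the Marcinkiewicz--Zygmund inequality. This gives
$|K*X|_4\lesssim\lambda^{-3}\|K\|_{L^2}|X|_4$ for any kernel $K$. Hence
$[\bR g]_4\lesssim\lambda^{-31}$. Let $\fq$ correspond to $\fp_0$. Interpolating with
\eqref{e:energy} and \eqref{e:R}, we get
\[
[\bD g]_\fq+[\bR g]_\fq\lesssim\lambda^{-124/\fp_0}=o(\lambda^{-1/32}).
\]
By Lemma~\ref{l:forms}, applied to $\tilde F$,
\[
\pp{\phi,[\cA[\tilde F],\chi]g}
=\big(\fh(\bD\phi,\chi\bD g)-\fh(\chi\bD\phi,\bD g)\big)
-\fh(\bD\phi,\bR g)+\fh(\bR\phi,\bD g).
\]
On the support of $\mu$ we have $\delta^{1/4}\le\lambda^{1/32}$. So the bracket is $o(1)$
by Lemma~\ref{l:avg}(b). The other two terms are $O(J^{-1})+o(1)$ by Lemma~\ref{l:avg}(a)
and \eqref{e:R}. All these bounds are uniform in $\phi$.
\end{proof}

We can now define the coefficients in Theorem~\ref{t:main}. Let $e\cdot c_2=0$ and
$w_e=e\cdot\tilde F(u_0)$. Choose $g_k\in\sP$ with $\nn{w_e+\cL g_k}_{-1}\to0$. For
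$g\in\sP$ we have
\[
\nn g_1^2=-2\pp{g,\cL g},\qquad\text{hence}\qquad\nn g_1\le2\nn{\cL g}_{-1}.
\]
So $(g_k)$ converges for $\nn\cdot_1$. The limit $g_e$ is independent of the sequence and
linear in $e$. Define
\begin{equation}\label{e:GK}
\mathsf D(e)=|e|^2+\nn{g_e}_1^2=|e|^2+2\pp{w_e,g_e}.
\end{equation}
We set $\sigma=\mathsf D(e_2)$ if $c>0$, and $e\cdot D^\eff e=\mathsf D(e)$ if $c=0$. Under
(B) we set $\sigma=1$.

The upper bounds in Theorem~\ref{t:main} follow from $\nn{g_e}_1\le2\nn{w_e}_{-1}$ and
\eqref{e:w}. If $e\cdot F$ is affine, then $g_e=0$. Conversely, suppose $g_e=0$. By
\eqref{e:cont}, $\pp{\phi,w_e}=-\lim_k\pp{\cL^*\phi,g_k}=0$ for all $\phi\in\sP$. The
formula in \eqref{e:w} then shows that $e\cdot\tilde F=0$, so $e\cdot F$ is affine.

\subsection{The Ansatz for the quadratic part}\label{s:ansatz}

Call a family $f=f^\tau$ \emph{admissible} if it lies in a fixed chaos $n_0\ge1$, has
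momenta at most $\ell$, and satisfies $\|(1+\cQ)f\|\lesssim1$. Its microscopic version is
$\bar f(\eta)=f((\det\Sigma_\tau)^{1/2}\eta(\Sigma_\tau\cdot))$. The map $f\mapsto\bar f$
is unitary and replaces each momentum $p$ by $\Sigma_\tau^{-1}p$. So $\bar f$ has momenta
at most $\ell\tau^{-1/2}$, and $\|\bar f\|_1\lesssim\tau^{-1/2}$. Let
$\cL^\eff=-\frac12\sum_{i,j}D^\eff_{ij}\cQ_{ij}$ be the generator of \eqref{e:SHE}.

\begin{proposition}\label{p:ansatz}
Let $c>0$ and let $f$ be admissible. There is a slow $s$ such that
\[
\|s-\bar f\|\lesssim\Lambda^{-1/2},\qquad\|(\tfrac{11}{10})^\cN s\|_1\lesssim\tau^{-1/2},
\qquad\|\cQ_1^{1/2}s\|=o(\tau^{-1/2}),
\]
and, with $\cL_\sigma=-\frac12(\cQ_1+\sigma\cQ_2)+\cA_++\cA_-$,
\[
\|\cL_\sigma s-\tau^{-1}\overline{\cL^\eff f}\|_{-1}=o(\tau^{-1/2}).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: construction.} For $y\ge0$ let
\[
\gamma(y)=\Big(1+\frac{3c^2y}{8\pi\sqrt\sigma}\Big)^{2/3},\qquad\text{so that}\qquad
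\gamma'=\frac{c^2}{4\pi\sqrt{\sigma\gamma}} .
\]
As a multiplier, $\gamma$ means $\gamma(\log_+(1/\cM))$. Put
$\cG=2(\gamma\cQ_1+\sigma\cQ_2)^{-1}$. Let $\cA^\sharp_+$ be $\cA_+$ with its amplitude
restricted to the window
\[
\Lambda\cM\le|r|^2\le\Lambda^{-1},\qquad r=(q-q')/2,
\]
where $\cM$ is evaluated on the incoming momenta. Put $\cA_-^\sharp=-(\cA^\sharp_+)^*$ and
$\cA_\pm^\flat=\cA_\pm-\cA^\sharp_\pm$. Define
\[
s_0=\bar f,\qquad s_{k+1}=\cG\cA^\sharp_+s_k,\qquad s=\sum_{k=0}^Ns_k .
\]
Then $s$ is slow for large $\tau$.

\emph{Step 2: two integrals.} In the window, $q$ and $q'$ are the two largest outgoing
momenta. So the second part of Lemma~\ref{l:vertex} applies. Put $y=\log(1/(2|r|^2))$. On
the outgoing momenta we have $\cQ_j=2r_j^2+O(|r|^2/\Lambda)$. Hence, up to factors
$1+O(\ell/\Lambda)$,
\[
\cG=(\gamma(y)r_1^2+\sigma r_2^2)^{-1},\qquad |v|^2=\frac{c^2}{4\pi^2}(e_1\cdot p_k)^2 .
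\]
In polar coordinates $\mathrm dr=\frac12|r|^2\dd y\dd\vartheta$, and
\[
\int_0^{2\pi}\frac{\mathrm d\vartheta}{\gamma\cos^2\vartheta+\sigma\sin^2\vartheta}
=\frac{2\pi}{\sqrt{\gamma\sigma}},\qquad
\int_0^{2\pi}\frac{\cos^2\vartheta\dd\vartheta}{(\gamma\cos^2\vartheta+\sigma\sin^2\vartheta)^2}
=\frac{\pi}{\gamma^{3/2}\sqrt\sigma}.
\]
The variable $y$ ranges over $[0,\log_+(1/\cM)]$, minus intervals of length $O(W)$ at the
two ends. Since $\gamma'$ is bounded, we obtain, for $a\in\{\frac34,1\}$,
\begin{align}
(\cA_+^\sharp)^*\cG\cA_+^\sharp
&=\tfrac{1+O(\ell/\Lambda)}2\,\cQ_1\int\gamma'\dd y=\tfrac12(\gamma-1+O(W))\,\cQ_1,
\label{e:flow}\\
(\cA_+^\sharp)^*\cG\,\gamma^a\cQ_1\,\cG\cA_+^\sharp
&=\tfrac{1+O(\ell/\Lambda)}2\,\cQ_1\int\gamma^{a-1}\gamma'\dd y
\le\tfrac{1+o(1)}{2a}\,\gamma^a\cQ_1 .\label{e:contract}
\end{align}

\emph{Step 3: bounds on $s$.} We have
$\langle\bar f,\gamma^a\cQ_1\bar f\rangle\lesssim\ell^{2(a-1)/3}/\tau$. By
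\eqref{e:contract}, $\langle s_k,\gamma^a\cQ_1s_k\rangle$ contracts by a factor $0.7$ at
each step. The first expression in \eqref{e:flow} is $O(\gamma\cQ_1)$, so
\[
\|s_{k+1}\|_1^2\lesssim\langle s_{k+1},\cG^{-1}s_{k+1}\rangle
\lesssim\langle s_k,\gamma\cQ_1s_k\rangle .
\]
Using $a=1$ and $a=3/4$ respectively,
\begin{equation}\label{e:sk}
\|s_k\|_1^2\lesssim0.7^k\tau^{-1},\qquad
\|\cQ_1^{1/2}s_k\|^2\lesssim0.7^k\ell^{-1/6}\tau^{-1}.
\end{equation}
For $k\ge1$ we have $\cM\ge\Lambda/\tau$ on the support of $s_k$. Since
$0.7\cdot1.1^2<1$, the first three claims follow.

\emph{Step 4: the equation.} We have $\cA_+^\sharp s_k=\cG^{-1}s_{k+1}$. Also
$\cA^\sharp_-\bar f=0$, because the range of $\cA^\sharp_+$ lies in
$\{\cQ\ge\Lambda/\tau\}$. By \eqref{e:flow},
\[
-\tfrac12(\cQ_1+\sigma\cQ_2)s_k+\cA_-^\sharp s_{k+1}=-\cG^{-1}s_k+O(W)\cQ_1s_k .
\]
Summing over $k$, the terms $\cG^{-1}s_k$ telescope:
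\[
\cL_\sigma s=-\cG^{-1}\bar f+\sum_{k<N}O(W)\cQ_1s_k+(\cA^\flat_++\cA^\flat_-)s
+\tfrac12(\gamma-1)\cQ_1s_N+\cG^{-1}s_{N+1}.
\]
On the support of $\bar f$ we have $\gamma=(1+o(1))D^\eff_{11}\ell^{2/3}$. Thus
$-\cG^{-1}\bar f$ equals $\tau^{-1}\overline{\cL^\eff f}$ up to $o(\tau^{-1})$ in $L^2$,
and so up to $o(\tau^{-1/2})$ in $\|\cdot\|_{-1}$. By \eqref{e:sk}, the sum has
$\|\cdot\|_{-1}$ norm $O(W\ell^{-1/12}\tau^{-1/2})$. The last two terms have norm
$O(\ell\,0.7^{N/2}\tau^{-1/2})$.

For $\cA^\flat_\pm$, let $\cW=\cQ_1^{1/4}\cM^{3/4}\le\cM$. On the outgoing momenta,
$\cW\gtrsim|r_1|^{1/2}(\cM+|r|^2)^{3/4}$, with $\cM$ the incoming value. Also
$|\theta(q)\theta(q')|\lesssim(1+|r|)^{-1}$. The integral of $(1+|r|)^{-2}\cW^{-1}$ over
the complement of the window is therefore $O(W)$. Lemma~\ref{l:vertex} with $\omega=\cW$
gives $\|\cW^{-1/2}\cA^\flat_+\phi\|\lesssim n\sqrt W\|\cQ_1^{1/2}\phi\|$ on the $n$-th
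chaos. By duality and H\"older's inequality,
\[
\|\cA_+^\flat s_k\|_{-1}+\|\cA_-^\flat s_k\|_{-1}
\lesssim(n_0+k)\sqrt W\,\|\cQ_1^{1/2}s_k\|^{1/4}\|s_k\|_1^{3/4}.
\]
By \eqref{e:sk}, the sum over $k$ is $O(\sqrt W\ell^{-1/48}\tau^{-1/2})=o(\tau^{-1/2})$.
\end{proof}

\subsection{Proof of Theorems~\ref{t:main} and~\ref{t:semi}}

We first combine the two layers. Let $\kappa=21/20$.

\begin{proposition}\label{p:key}
Let Assumption~\ref{a:F} hold, let $f$ be admissible and let $\eps>0$. There are
$\psi=\psi^\tau$ of finite degree such that
\[
\|\psi-\bar f\|\lesssim_\eps\Lambda^{-1/2},\qquad
\|\kappa^\cN\psi\|_1\lesssim_\eps\tau^{-1/2},\qquad
\limsup_{\tau\to\infty}\sqrt\tau\,\|\cL\psi-\tau^{-1}\overline{\cL^\eff f}\|_{-1}\lesssim\eps .
\]
\end{proposition}

\begin{proof}
If $c>0$, let $s$ be given by Proposition~\ref{p:ansatz} and put $g^1=0$. If $c=0$, let
$s=\bar f$. Under (A), for each $j$ with $e_j\cdot c_2=0$, Theorem~\ref{t:FD} provides
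$g^j\in\sP$ with $\nn{w_{e_j}+\cL g^j}_{-1}\le\eps$. Then
$\nn{g^j-g_{e_j}}_1\le2\eps$. Under (B) put $g^2=0$. Define
\[
\psi=s-\sum_j\cT^j_{g^j}s .
\]
The first two claims follow from Lemma~\ref{l:two}(a) and Proposition~\ref{p:ansatz}.

Next choose a polynomial $P$ with the same $c_0,c_1,c_2$ as $F$. We take $P$ close to $F$
in $L^{\fp_0}$ under (A). Under (B) we take it close in $L^\fp$, with $P_2=F_2$. If $P$ is
close enough, then
\[
\limsup_{\tau\to\infty}\sqrt\tau\,\|\cA[F-P]\psi\|_{-1}\le\eps .
\]
Under (A) this follows from \eqref{e:hyper}, since $\fq-1\le\kappa^2$. Under (B) we have
$\psi=s$, and Lemma~\ref{l:avg}(a) with hypercontractivity gives
\[
\|\cA[F-P]s\|_{-1}\lesssim\|F-P\|_{L^\fp}(1+C^N\delta_\tau^a)\|s\|_1 .
\]

Put $r_j=\tilde P_j(u_0)+\cL_Pg^j$ and $d_{ij}=\pp{P_i(u_0),g^j}$. By \eqref{e:hyper},
\eqref{e:w} and \eqref{e:GK}, we may also assume that, whenever
$e_i\cdot c_2=e_j\cdot c_2=0$,
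\[
\nn{r_j}_{-1}\le2\eps,\qquad
\mathbf 1_{i=j}+d_{ij}+d_{ji}=D^\eff_{ij}+O(\eps).
\]
Since $\cA_0s\simeq0$, Lemma~\ref{l:two}(c),(d) yields
\[
\cL_P\psi\simeq\big(-\tfrac12\cQ+\cA_++\cA_-\big)s-\sum_{i,j}d_{ij}\cQ_{ij}s
-\sum_j\cT^j_{r_j}s .
\]
If $c=0$, the first two terms give $\tau^{-1}\overline{\cL^\eff f}$ up to
$O(\eps\tau^{-1/2})$. The last is $O(\eps\tau^{-1/2})$ by Lemma~\ref{l:two}(b).

If $c>0$, then $d_{11}=d_{21}=0$. The terms $d_{12}\cQ_{12}s$ and $\cT^1_{r_1}s$ are
bounded by $C_\eps\|\cQ_1^{1/2}s\|+o(\tau^{-1/2})=o(\tau^{-1/2})$. The term $\cT^2_{r_2}s$
is $O(\eps\tau^{-1/2})$. What remains is $\cL_\sigma s$ up to $O(\eps\tau^{-1/2})$, and
Proposition~\ref{p:ansatz} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:semi}]
Write $Y_tf=\bE[f(\eta^\tau_{t_0+t})\mid\cF^\tau_{t_0}]$. This is a contraction from
$L^r(\PP)$ to $L^r$. Let $f$ be a fixed element of one chaos $n_0\ge1$, with compactly
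supported Fourier kernel. Apply Lemma~\ref{l:ito} to the function $\psi$ of
Proposition~\ref{p:key}, and let $\tau\to\infty$ and then $\eps\to0$. We obtain
\[
Y_tf=Y_0f+\int_0^tY_{t'}\cL^\eff f\dd t'+o(1)\qquad\text{in }L^2,
\]
uniformly in $t_0\ge0$ and $t\le T$. The same holds for each $(\cL^\eff)^kf$, and
$\|(\cL^\eff)^kf\|\le C^k\|f\|$. Iterating the identity produces the exponential series, so
$Y_tf=Y_0P^\eff_tf+o(1)$ uniformly for $t\le T$.

For $t\ge T$, condition first on $\cF^\tau_{t_0+t-T}$. This gives
$\|Y_tf\|_{L^2}\le\|P^\eff_Tf\|+o(1)$. Also $\|P_t^\eff f\|\le\|P^\eff_Tf\|$, which tends
to zero as $T\to\infty$. So the claim holds for this $f$ with $r=2$. By linearity and
density it holds for all $f\in L^2(\PP)$. It then holds for bounded $f$ and every $r$, and
by density for all $f\in L^r(\PP)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Apply Theorem~\ref{t:semi} successively to bounded functions of
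$\eta^\tau_{t_k},\dots,\eta^\tau_{t_1}$. This gives convergence of the finite-dimensional
distributions of $\eta^\tau$, also under the weight
$\frac{\mathrm d\mathbb Q}{\mathrm d\PP}(\eta_0^\tau)$. For $\varphi\in\cS$ we have
$X_t:=u^\tau_t(\varphi)=\eta_t^\tau(\varphi_\tau)$, with
$\hat\varphi_\tau(p)=\theta(\Sigma_\tau^{-1}p)\hat\varphi(p)$. As
$\varphi_\tau\to\varphi$ in $L^2$, the same convergence holds for $u^\tau$.

By Mitoma's criterion, it remains to prove that $X$ is tight in $C([0,T])$. The weight has
a fixed law, so we may assume $\mathbb Q=\PP$. We control $X$ on a grid of mesh
$\ell^{-4}$, and then between grid points.

Let $f$ be the element of the first chaos with kernel
$\hat\varphi_\tau\mathbf 1_{|p|\le\ell}$. It is admissible; let $\psi$ be given by
Proposition~\ref{p:key}. Then $\|X_t-\psi(\eta_{\tau t})\|_{L^2}$ decays faster than any
power of $\ell$. By a union bound, this difference tends to zero in probability uniformly
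on the grid. At the grid points, \eqref{e:dynkin} reads
\[
\psi(\eta_{\tau t})-\psi(\eta_0)=M^\psi_{\tau t}+\int_0^t\cL^\eff f(\eta^\tau_{t'})\dd t'+I_t ,
\]
where $\limsup_\tau\|\sup_{t\le T}|I_t|\|_{L^2}\lesssim\eps$ by \eqref{e:ito}. The integral
has increments $O(|t-t'|)$ in $L^2$. Let $r=1+\kappa^2>2$. By the Burkholder--Davis--Gundy
inequality and hypercontractivity,
\[
\|M^\psi_{\tau t}-M^\psi_{\tau t'}\|_{L^r}
\lesssim(\tau|t-t'|)^{1/2}\|\kappa^\cN\psi\|_1\lesssim_\eps|t-t'|^{1/2}.
\]
So the martingale and the integral are tight by Kolmogorov's criterion.

Between grid points, apply \eqref{e:dynkin} to $\bar\phi$, where
$\phi=\eta(\varphi_\tau)$. Split $\cL=\cL_P+\cA[F-P]$, for a polynomial $P$ with the same
$c_0,c_1,c_2$ as $F$ and $\|F-P\|_{L^\fp}\le\eps$. By \eqref{e:hyper} and \eqref{e:ito},
the contribution of $\cA[F-P]$ has supremum $O(\eps)$ in $L^2$. By \eqref{e:cont} and the
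$L^4$ version of \eqref{e:ito}, the rest oscillates on each grid interval by
$O_P((\ell\cdot\ell^{-4})^{1/2})$ in $L^4$. The fourth moment of its largest oscillation is
therefore $O_P(\ell^4\cdot\ell^{-6})=o(1)$. Since $\eps$ is arbitrary, $X$ is tight.
\end{proof}

\appendix
\section{The massive corrector}\label{s:app}

We prove Lemma~\ref{l:massive}. Let $\V$ be the Hilbert space with norm
$\|\phi\|_\V=\|(1+\cN+\cQ)^{1/2}\phi\|$. Motivated by \eqref{e:local}, define
\[
\cB_F(\phi,\psi)=\langle\phi,(\lambda+\lambda\cN+\tfrac12\cQ)\psi\rangle
-\E\int G[F](u_x)\cdot(\nabla b_x\phi\;b_x\psi-b_x\phi\;\nabla b_x\psi)\dd x .
\]
Let $F^\lambda=F\mathbf 1_{|F|\le1/\lambda}$, $w^\lambda=w\mathbf 1_{|w|\le1/\lambda}$,
$G=G[F^\lambda]$ and $\cB=\cB_{F^\lambda}$. By (A),
\begin{equation}\label{e:trunc}
\|F-F^\lambda\|_{L^2}+\|w-w^\lambda\|\lesssim\lambda^{\fp_0/2-1}.
\end{equation}
Interpolating the two cases of \eqref{e:mehler} bounds the $\frac12$-H\"older seminorm of
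$U_z(F^\lambda)'$ by $C\lambda^{-1}(1-z)^{-3/4}$. So both the supremum and the
$\frac12$-H\"older seminorm of $G$ are $O(\lambda^{-1})$.

\medskip\noindent\emph{Step 1: a bounded solution.}
The form $\cB$ is bounded on $\V$, with norm $O(\lambda^{-1})$, and
$\cB(\psi,\psi)\ge\lambda\|\psi\|_\V^2$. By the Lax--Milgram theorem there is $\psi\in\V$
with $\cB(\phi,\psi)=\langle\phi,w^\lambda\rangle$ for all $\phi\in\V$, and
$\|\psi\|_\V\lesssim\lambda^{-1}$. Take $\phi=(\psi-\lambda^{-2})_+$. Then
$\cD\phi=\mathbf 1_{\phi>0}\cD\psi$, so the antisymmetric term vanishes. We get
$\lambda\|\phi\|^2\le\langle\phi,w^\lambda-\lambda^{-1}\rangle\le0$. Arguing in the same
way for $-\psi$ gives $|\psi|\le\lambda^{-2}$.

\medskip\noindent\emph{Step 2: localisation.}
Let $\zeta_R$ be smooth, with $\mathbf 1_{B_R}\le\zeta_R\le\mathbf 1_{B_{R+1}}$ and bounded
gradient, and put $\Gamma_R=\Gamma(\zeta_R)$. This operator commutes with multiplication by
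functions of $\eta|_{B_R}$, and its range consists of functions of $\eta|_{B_{R+1}}$.
Suppose $\operatorname{supp}\rho\subset B_\varrho$. Put $L=2\varrho+1$,
$A_R=B_{R+L}\setminus B_{R-L}$ and
$\cE(A)=\E\int_A(|\cD_x\psi|^2+|\nabla\cD_x\psi|^2)\dd x$.

For $R\ge L$, test the equation with $\phi=(1-\Gamma_R)\psi$. The right-hand side is zero.
Consider the antisymmetric term at a point $x$. For $|x|\le R-\varrho$ its expectation
vanishes, because $G(u_x)(1-\Gamma_R)$ is symmetric. For $|x|\ge R+1+\varrho$ it vanishes
because $b_x\phi=b_x\psi$. The remaining points contribute $O(\lambda^{-1})\cE(A_R)$.

Since $1-\Gamma_R\ge(1-\Gamma_R)^2$, the symmetric terms are at least
$\lambda\|\phi\|_\V^2-C\cE(A_R)$. Therefore
\[
\cE(B_{R+L}^c)\le\|(1-\Gamma_R)\psi\|_\V^2\le C\lambda^{-2}\cE(A_R).
\]
Adding $C\lambda^{-2}\cE(B^c_{R+L})$ to the two outer terms (hole filling) gives
\[
\cE(B^c_{R+L})\le(1+\lambda^2/C)^{-1}\cE(B^c_{R-L}).
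\]
Iterate this and fix $R=\lambda^{-3}$. Then $\|(1-\Gamma_R)\psi\|_\V$ is smaller than any
power of $\lambda$.

\medskip\noindent\emph{Step 3: smoothing.}
Let $z=1-\lambda^{40}$, $T=z^\cN$ and $g_0=T\Gamma_R\psi$. By Mehler's formula,
\[
\|\cD g_0\|_{L^2(\R^2)}\le(1-z^2)^{-1/2}\lambda^{-2}\le\lambda^{-22}\qquad\text{almost surely.}
\]
We claim that $[G(u_x),T]$ has norm $O(\lambda^{-1}(1-z)^{1/4})$ on $L^2(\PP)$. Let
$\tilde\eta=z\eta+\sqrt{1-z^2}\,\eta'$, with $\eta'$ an independent copy of $\eta$. Then
\begin{align*}
|\langle X,[G(u_x),T]Y\rangle|
&=\big|\E\big[X(\eta)Y(\tilde\eta)(G(u_x)-G(\tilde u_x))\big]\big|\\
&\lesssim\lambda^{-1}\E\Big[|X(\eta)||Y(\tilde\eta)|
\big((1-z)^{1/2}|u_x|^{1/2}+(1-z)^{1/4}|u_x'|^{1/2}\big)\Big].
\end{align*}
For the second term, use that $u'_x$ is independent of $X(\eta)$. For the first, use
$\|u_xT\|\lesssim\sup_n\sqrt{n+1}\,z^n\lesssim(1-z)^{-1/2}$, which gives
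$\||u_x|^{1/2}T\|\lesssim(1-z)^{-1/4}$. This proves the claim.

As $b_xT=zTb_x$, it follows that
\[
\cB(\phi,g_0)=\cB(T\phi,\Gamma_R\psi)+O(\lambda^8)\|\phi\|_\V .
\]
Also $\|(1-T)\phi\|\le(1-z)^{1/2}\|\phi\|_\V$. Replacing $F^\lambda$ by $F$ in
$\cB(\phi,g_0)$ costs $O(\|F-F^\lambda\|_{L^2}R\lambda^{-22})\|\phi\|_\V$. With Step 2 and
\eqref{e:trunc}, we conclude that
\begin{equation}\label{e:g0}
|\cB_F(\phi,g_0)-\langle\phi,w\rangle|\lesssim\lambda^8\|\phi\|_\V\qquad(\phi\in\V).
\end{equation}

\medskip\noindent\emph{Step 4: polynomials.}
On functions of $\eta|_{B_{R+2}}$, the map $g\mapsto\cB_F(\cdot,g)\in\V^*$ is continuous
for the norm $\|g\|_\V+\big\|\,\|\cD g\|_{L^2(\R^2)}\big\|_{L^4}$. In this norm $g_0$ is a
limit of polynomials with kernels in $C_c^\infty(B_{R+2})$. To see this, first apply
$\Gamma(\zeta_{R+1}C_k\zeta_{R+1})$, where $C_k$ projects onto the first $k$ Fourier modes
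of a large square. Then use the density of polynomials in finite-dimensional Gaussian
Sobolev spaces. So \eqref{e:g0} holds for such a polynomial $g$ with
$\big\|\,\|\cD g\|_{L^2(\R^2)}\big\|_{L^4}\lesssim\lambda^{-22}$.

\medskip\noindent\emph{Step 5: translation averages.}
The residual $E=(\lambda+\lambda\cN+\frac12\cQ-\cA[F])g-w$ is square integrable and depends
only on $\eta|_{B_{R'}}$, where $R'=R+O(1)$. For $\phi\in\sP$ we thus have
$\pp{\phi,E}=\langle\Phi,E\rangle$, with $\Phi=\int\Gamma_{R'}\phi_x\dd x$. The variable
$\Phi$ is centred and $\cD\Phi=\zeta_{R'}\Gamma_{R'}\bD\phi$. Hence
$\|\Phi\|_\V\lesssim R\,\nn{(\cN+\cQ)^{1/2}\phi}$. By \eqref{e:local} and \eqref{e:g0},
\[
|\pp{\phi,E}|\lesssim\lambda^5\,\nn{(\cN+\cQ)^{1/2}\phi}.
\]
Finally, discard the chaoses $0$ and $1$ of $g$. This at most doubles the bound on $\cD g$.
It does not change $\pp{\phi,E}$, because $\cA[F]\eta(\varphi)$ vanishes in $\sK$ for
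$\varphi\in C_c^\infty$. Now $g\in\sP$, and \eqref{e:massive} follows for small $\lambda$,
first for $\phi\in\sP$ and then by density. \qed

\end{document}
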